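\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Av}{\mathop{\rm Av}\nolimits}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{3mm}{3mm}\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Stable minimal submanifolds in quarter-pinched spheres:
a counterexample to the Lawson--Simons conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Summary.}
We construct a strictly $1/4$-pinched metric on $S^{15}$ which has a closed, oriented, smoothly embedded, strictly stable minimal submanifold of dimension 7. This disproves a conjecture of Lawson and Simons from 1973. It follows that no stochastic differential equation on this sphere satisfies the pointwise criterion for stability of the seventh moment. The submanifold is made by tying together many small spheres along a random hypergraph.

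\noindent{\bf Running Title:} The Lawson--Simons Conjecture.

\section{Introduction}

This paper concerns the extent to which positive curvature allows a random flow to contract volume. We first recall how the question arises.

\bigskip
\noindent{\bf A.}
Let $F_t$ be the flow of a stochastic differential equation (SDE)
$$dx_t=\sum_{i=1}^m X^i(x_t)\circ dB^i_t+X^0(x_t)\,dt$$
with smooth coefficients on a closed Riemannian manifold $M$. For a unit vector $v$ define $H_p$ by
$\frac{d}{dt}\big|_{t=0}\E|TF_t(v)|^p=\frac p2H_p(v,v)$.
If $H_p<0$ the flow is strongly $p^{th}$-moment stable, and this restricts the topology. For $p=1$ it gives $\pi_1(M)=0$ by Elworthy \cite{E}, a theorem which Li \cite{Li} carried over to h-Brownian systems on noncompact manifolds. For integer $p$ it gives $\pi_1(M)=\dots=\pi_p(M)=0$, by Elworthy and Rosenberg \cite{ER}. The gradient Brownian system on the unit sphere $S^n$ has $H_p=p-n$. One would like to know whether the hypothesis of the sphere theorem is enough to produce such flows.

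\bigskip
\noindent{\bf B.}
The obstruction is a stable minimal submanifold. For a submanifold $\Sigma$ with second fundamental form $A$, mean curvature $H$ and orthonormal tangent frame $e_i$, define the Jacobi operator $J$ on normal fields by
$$Q(u)=\int\langle Ju,u\rangle=\int |\nabla u|^2-|\langle A,u\rangle|^2-\sum_iR(e_i,u,u,e_i).$$
A closed minimal $\Sigma$ is {\it stable} if $Q\ge0$ and {\it strictly stable} if $Q$ is positive definite. Lawson and Simons \cite{LS} showed that round spheres have no stable submanifolds or currents, by the averaging argument on which \cite{ER} builds. They proposed the following.

\bigskip
\noindent{\bf Conjecture.} {\it A closed, simply connected, strictly $1/4$-pinched Riemannian manifold contains no closed stable minimal submanifold, and more generally no stable current, of positive dimension and codimension.}

\bigskip
The conclusion is known under stronger pinching, by Howard \cite{H} and by Shen and Xu \cite{SX}, whose constant is $0.77$. The conjecture holds for minimal two-spheres \cite{Am,MM}, and there are results for pinched hypersurfaces of Euclidean space \cite{HW} and for conformal spheres \cite{FT}. In the other direction, the projective spaces are weakly $1/4$-pinched and have stable submanifolds, and so does a $1/5$-pinched Berger sphere \cite{TU}.

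\bigskip
\noindent{\bf C. Main results:}
The conjecture is false, even for smooth embedded submanifolds.

\bigskip
\noindent{\bf Theorem \ref{main}} {\it There is a smooth metric on $S^{15}$, with all sectional curvatures in the interval $(0.294,\,1.17)$, which has a closed, connected, oriented, embedded, strictly stable minimal submanifold of dimension $7$.}

\bigskip
Note that $4\times0.294>1.17$. In terms of flows we have:

\bigskip
\noindent{\bf Corollary \ref{sde}} {\it On this strictly $1/4$-pinched sphere no SDE satisfies $H_7<0$.}

\bigskip
\noindent{\bf D.}
In section 2 we find a homogeneous distribution of 7-planes on $S^{15}$ whose second variation becomes positive once the curvatures between these planes and their normal spaces are lowered. Such a lowering can be carried out along a submanifold without losing the pinching. The difficulty is that a submanifold approximating the distribution has many sheets, and they can move independently. In section 3 we construct a complete minimal submanifold with three planar ends which acts as a spring between them. In section 4 we join the sheets by copies of it chosen at random. Section 5 shows that every variation of bounded energy is then close to an ambient vector field, and section 6 completes the proof.

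Several devices are borrowed. The change of curvature along a submanifold is a case of Gromov's local flexibility, see \cite{BH}. Necks of Lawlor's type \cite{La} were glued to a plane by Arezzo and Pacard \cite{AP}. That many small obstacles act as a potential goes back to Cioranescu and Murat \cite{CM}. The use of a matching to close up nearly fitting pieces follows Kahn and Markovic \cite{KM}.

\section{A Distribution of Planes on the 15-Sphere}

{\bf A.}
The group $G={\rm Spin}(9)$ acts transitively on $M=S^{15}$. It preserves the Hopf fibration over $S^8$, whose base has curvature 4. The horizontal and vertical spaces ${\cal H}$, ${\cal V}$ are the spin and vector representations of the isotropy group ${\rm Spin}(7)$. In particular there is no nonzero invariant vector field. Let ${\cal O}$ be O'Neill's tensor for the round metric, so that $|{\cal O}_XU|=|X||U|$ and $|{\cal O}_XY|=|X\wedge Y|$ for $X,Y\in{\cal H}$, $U\in{\cal V}$.

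Let $g$ be the round metric multiplied by $t$ on ${\cal V}$. We compute with $t=1.15$. The resulting strict inequalities persist for nearby $t$, and $t$ will be fixed in Proposition \ref{macro}. Let $\Gr$ be the bundle of oriented 7-planes, and put
$${\cal I}=(0.294,\,1.17),\qquad \kappa=0.295 .$$

\begin{lemma}\label{alg}
There is a smooth invariant field $E_P$, $P\in\Gr$, of algebraic curvature tensors such that:

(i) $E_P(a,b,\cdot,\cdot)=0$ for $a,b\in P$;

(ii) the sectional curvatures of $R$ and of $R+E_P$ lie in ${\cal I}$;

(iii) if $P\subset{\cal H}$ or $P={\cal V}$, then $R+E_P$ has curvature $\kappa$ on every plane spanned by a vector in $P$ and a vector in $P^\perp$.
\end{lemma}

\pf
Given an orthogonal splitting into two subspaces, write a decomposable bivector as $(X+U)\wedge(Y+U')=\alpha+\beta+\gamma$ with $\alpha=X\wedge Y$ and $\beta=U\wedge U'$. The mixed part $\gamma$ is a matrix of rank at most two whose two singular values have product $|\alpha||\beta|$. So $|\gamma|^2\ge2|\alpha||\beta|$. Say that a curvature tensor has type $(k_1,k_2,k_3)$ if its value on such bivectors is
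$$k_1|\alpha|^2+k_2|\beta|^2+k_3|\gamma|^2+3B(\alpha,\beta),$$
where $B$ is bilinear and $|B(\alpha,\beta)|\le2(t-1)|\alpha||\beta|$. Its sectional curvatures exceed $k$ if all $k_i>k$ and
\begin{equation}\label{pinch}
\sqrt{(k_1-k)(k_2-k)}+|k_3-k|>3(t-1)=0.45 .
\end{equation}
They are less than $k$ if all $k_i<k$ and (\ref{pinch}) holds.

By O'Neill's formulas \cite[Chapter 9]{Be}, $R$ has type $(4-3t,\,1/t,\,t)$ for ${\cal H}\oplus{\cal V}$. Here $B$ is the normal curvature of the fibres, which is $t-1$ times a commutator of two Clifford multiplications. For $k=1.17$ the left side of (\ref{pinch}) exceeds $0.451$, and for $k=0.294$ it exceeds $0.85$.

If $P\subset{\cal H}$ or $P={\cal V}$, let $R+E_P$ be the tensor of type $(k_1,t,\kappa)$ for $P\oplus P^\perp$ which agrees with $R$ on $\Lambda^2P$. Thus $k_1=4-3t$ or $1/t$. For $k=0.294$ the left side of (\ref{pinch}) is at least $\sqrt{0.256\times0.856}>0.46$, and for $k=1.17$ it exceeds $0.87$. Condition (i) is linear and (ii) is open and convex. So we may extend $E$ near these planes, cut it off, and average over $G$. \eop

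For $u\in P^\perp$ put $\langle\Psi_Pu,u\rangle=-\sum_iE_P(e_i,u,u,e_i)$, where $e_i$ is an orthonormal basis of $P$.

\begin{lemma}\label{lower}
Let $\Sigma^7$ be a closed immersed minimal submanifold of $(M,g)$. Let $\zeta:\Sigma\to[0,1]$ be smooth with support disjoint from the multiple points. There is a metric with curvatures in ${\cal I}$ for which $\Sigma$ is minimal with Jacobi operator $J+\zeta\Psi$.
\end{lemma}

\pf
By (i) and a partition of unity, $\zeta E_{T\Sigma}$ is a finite sum of Kulkarni--Nomizu products of forms $dy\otimes dy$ with symmetric tensors $k$, where the functions $y$ vanish on $\Sigma$. With the appropriate normalization, $g-\sum y^2k$ has curvature $R+\zeta E$ along $\Sigma$. Consider $g-\chi\sum y^2k$, where $\chi$ is a function of $\log{\rm dist}(\cdot,\Sigma)/\log\delta$, equal to 1 at distances below $\delta^2$ and to 0 at distances above $\delta$. As $\delta\to0$ this metric tends to $g$ in $C^1$ and its curvature is $R+\chi\zeta E+o(1)$. So its sectional curvatures lie in ${\cal I}$. It agrees with $g$ to first order along $\Sigma$, so only the curvature term of $J$ changes. \eop

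\noindent{\bf B.}
For a finite measure ${\bf V}$ on $\Gr$ and a vector field $V$ on $M$ set
\begin{eqnarray*}
Q_{\bf V}(V)&=&\int\Big\{\sum_i|(\nabla_{e_i}V)^\perp|^2+({\rm div}_PV)^2
-\sum_{i,j}\langle\nabla_{e_i}V,e_j\rangle\langle\nabla_{e_j}V,e_i\rangle\\
&&\qquad-\sum_iR(e_i,V,V,e_i)\Big\}\,d{\bf V}(P).
\end{eqnarray*}
If ${\bf V}$ is stationary this is the second derivative of its mass along the flow of $V$. Every invariant ${\bf V}$ is stationary, since its first variation is an invariant vector field. If ${\bf V}$ is the measure defined by a closed minimal submanifold then $Q_{\bf V}(V)=Q(V^\perp)$. Write $\mathfrak g$ for the Killing fields generated by $G$.

\begin{proposition}\label{macro}
There are $t$ arbitrarily close to $1.15$ and a nonempty weakly open set of invariant probability measures ${\bf V}$ such that $Q_{\bf V}$ is strongly elliptic, its null space is $\mathfrak g$, and
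$$Q_{\bf V}(V)+\int\langle\Psi V^\perp,V^\perp\rangle\, d{\bf V}\ \ge\ c\|V\|_{H^1}^2,\qquad c=c({\bf V})>0 .$$
\end{proposition}

\pf
Let $Q_h$, $Q_v$, $Q_{\rm all}$ correspond to the uniform measures on horizontal, vertical and all planes. A prime will denote the addition of the $\Psi$ term. The main point is that
\begin{equation}\label{pos}
Q_h'(V)+\tfrac1{40}Q_v'(V)\ge c\|V\|^2 .
\end{equation}
Write $V=X+U$. In this proof norms are $L^2$ norms for the round metric, and $\nabla$ is the derivative in horizontal directions, projected to ${\cal H}$ for $X$ and to ${\cal V}$ for $U$.

\medskip
{\it The horizontal form.} Let $D=\nabla X\in{\rm End}\,{\cal H}$, let $\Omega$ be its skew part, and let $\sigma_2=({\rm tr}D)^2-{\rm tr}D^2$. The flow of $V$ tilts a horizontal vector $e$ at the rate $\Theta(e)=\nabla_eU+2{\cal O}_eX$. The second derivative of the volume of a horizontal plane $P$ is therefore that of its projection to $S^8$, plus $t|\Theta|_P|^2$. Average over $P={\cal H}\cap z^\perp$, with $z$ a uniform unit vector, using
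$$\E\big(|D^*z|^2-\langle Dz,z\rangle^2\big)=\tfrac7{80}|D|^2+\tfrac1{20}|\Omega|^2-\tfrac1{80}\sigma_2,
\qquad \E\,\sigma_2(D|_P)=\tfrac34\sigma_2 .$$
The curvature term averages to $4(7-\frac78)|X|^2$. Hence
\begin{eqnarray}
Q_h&=&\tfrac7{80}\|D\|^2+\tfrac1{20}\|\Omega\|^2+\tfrac{59}{80}{\textstyle\int}\sigma_2-\tfrac{49}2\|X\|^2+\tfrac78t\|\Theta\|^2,\label{Qh}\\
Q_h'&=&Q_h+7t(t-\kappa)\|U\|^2+\tfrac78(4-3t-\kappa)\|X\|^2 .\nonumber
\end{eqnarray}

Put $\delta U=\sum{\cal O}_{e_i}\nabla_{e_i}U$, summed over a basis of ${\cal H}$. Then
\begin{equation}\label{boch}
\|\Theta\|^2=\|\nabla U\|^2+28\|X\|^2-4\langle\delta U,X\rangle,\qquad
\|\delta U\|^2=\|\nabla U\|^2+48\|U\|^2 .
\end{equation}
For the second identity, integrate the off-diagonal terms of $|\delta U|^2$ by parts to obtain commutators. The vertical derivatives arising from them have as coefficient the trace of a product of three Clifford multiplications on $\R^8$, which is zero. What remains is an invariant quadratic form in $U$, so a constant multiple of $|U|^2$. To find the constant take the gradient $X_0+U_0$ of a linear function $f$, scaled so that $\|X_0\|^2=8$ and $\|U_0\|^2=7$. Then
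$$\nabla_eU_0=-{\cal O}_eX_0,\qquad \nabla_eX_0=-fe-{\cal O}_eU_0 .$$
So $\|\nabla U_0\|^2=56$ and $\|\delta U_0\|^2=392$, giving 48. We also see that $\|\Omega\|^2=7\|X_0\|^2$ for this field.

\medskip
{\it Decomposition.} We may suppose that $V$ lies in the isotypic component of the representation of $G$ with highest weight $(m_1,\dots,m_4)$. Put $\mu=4\sum m_i$. Expanding along the fibres turns $X$ and $U$ into sections of homogeneous bundles over $S^8=G/{\rm Spin}(8)$. On a bundle of highest weight $\sigma$ the connection Laplacian is $4(C_9(m)-C_8(\sigma))$, where $C_n(m)=\sum m_i(m_i+n-2i)$. The branching rule $m_1\ge\sigma_1\ge\dots\ge m_4\ge|\sigma_4|$ shows that this is at least $\mu$. Also $|\delta U|^2\le7|\nabla U|^2$. Together with (\ref{boch}) this gives
$$\|D\|^2\ge\mu\|X\|^2,\qquad\|\nabla U\|^2\ge\mu_*\|U\|^2,\qquad\mu_*=\max(\mu,8).$$
Since $8(t-\kappa)=6.84$, completing the square in (\ref{boch}) yields
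\begin{equation}\label{minU}
\tfrac78t\|\Theta\|^2+7t(t-\kappa)\|U\|^2\ \ge\ \tfrac78t\Big(24-\frac{164.64}{\mu_*+6.84}\Big)\|X\|^2 .
\end{equation}

On a fibre $X$ is a function $S^7\to\R^8$. Its part of harmonic degree $j$ has the types
$$\sigma_j^+=(\tfrac j2+1,\tfrac j2,\tfrac j2,\tfrac j2)\quad(j\ge0),\qquad
\sigma_j^-=(\tfrac j2,\tfrac j2,\tfrac j2,\tfrac j2-1)\quad(j\ge1).$$
Integration by parts gives $\int\sigma_2=\langle{\cal W}X,X\rangle$, where ${\cal W}$ is the Weitzenb\"ock curvature for bundle valued 1-forms on $S^8$. On the type $\sigma$ it equals $2(C_8(\sigma)+7-j(j+6))$. This is $28+2j$ on $\sigma_j^+$ and $16-2j$ on $\sigma_j^-$.

The form $Q_v'$ is also diagonal in these types. The fibres are totally geodesic, and their normal connection is the flat derivative plus $t$ times Clifford multiplication. So in degree $j$
$$Q_v'\ge\Big(t^{-1}\big(\sqrt{j(j+6)}-t\sqrt7\big)^2-7\kappa\Big)\|X\|^2 .$$
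For $j\ge2$ the square is at least $(j-1.05)^2$.

\medskip
{\it The coefficients.} We have $\frac78(4-3t-\kappa)-\frac7{40}\kappa>0.171$. The right side of (\ref{minU}) is at least $12.986\|X\|^2$. The coefficient of each type of $X$ in our lower bound for (\ref{pos}) is as follows.

For $\sigma_j^+$ it exceeds $\frac{59}{80}\cdot28-24.5+12.9>9$.

For $\sigma_j^-$ with $j\ge2$, the branching rule gives $\mu\ge8j-4$, and the coefficient exceeds
$$10.95-0.775j-\frac{165}{8j+2.84}+\frac{(j-1.05)^2}{46}.$$
The sum of the first three terms is concave in $j$ and exceeds $0.6$ at $j=2$ and $j=7$. For $j\ge7$ the fraction being subtracted is less than $2.9$, while the remaining quadratic has minimum greater than $3.2$.

For $\sigma_1^-$ and $\mu\ge12$, the lower bound $0.6$ just found for $j=2$ applies a fortiori. The only other case is the spin representation, with $\mu=8$. Then $X$ is one of the fields $X_0$, and on including the term $\frac1{20}\|\Omega\|^2$ we get
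$$0.7+0.35+10.325-24.5+12.986+0.171>0.03 .$$
These margins are uniform, so we can keep back a small multiple of $\|U\|^2$. This proves (\ref{pos}), for $t$ near $1.15$ and for weights near $\frac1{40}$.

\medskip
{\it The null space.} If $\Theta=0$ then (\ref{boch}) gives $\|\nabla U\|^2=8\|U\|^2$, and $U$ determines $X$. Hence $\sum m_i\le2$. Of these representations only the adjoint and spin representations occur among vertical fields, once each. So $\ker\Theta$ is the sum of $\mathfrak g$ and a copy of the spin representation, on which $Q_h=-13.125\|X\|^2$. By (\ref{Qh}), the determinant of $Q_h$ on each isotypic component, modulo $\mathfrak g$, is a nonzero polynomial in $t$. Fix $t$ outside the countably many roots. Then $Q_h+\beta Q_v+\beta'Q_{\rm all}$ has null space $\mathfrak g$ for almost all $(\beta,\beta')$. Take $\beta$ near $\frac1{40}$ and $\beta'>0$ small. The symbol of $Q_{\bf V}$ is $\int|\xi^\top|^2|v^\perp|^2d{\bf V}$, which is now positive definite. So (\ref{pos}) and G\aa rding's inequality give the required bound. All three properties are open, since $\mathfrak g$ always lies in the null space. \eop

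\section{A Minimal Submanifold with Three Ends}

{\bf A.}
On a 7-dimensional submanifold with planar ends, a normal field $w$ with $\nabla w\in L^2$ has a limit $z_i$ in the mean on each end.

\begin{proposition}\label{tie}
There is $c_1>0$ such that for each $\vartheta>0$ there is a complete oriented minimal submanifold $T^7\subset\R^{15}$ with the following properties. It has three ends, which are graphs of functions $O(|x|^{-6})$ over affine planes $P_0,P_1,P_2$, no two parallel. There is a unit vector $\nu$ normal to $P_0$ and $P_1$, with $0\in P_0$ and $P_1\cap\R\nu\ne\emptyset$. For some $c_T>0$ and all $w$ as above,
\begin{equation}\label{T}
Q(w)\ge c_T\int|\nabla w|^2+c_1\langle z_0-z_1,\nu\rangle^2-\vartheta|z|^2 .
\end{equation}
As $\vartheta\to0$ the directions of $P_0,P_1$ converge to two planes which are transverse in $\nu^\perp$ and not orthogonal.
\end{proposition}

We call $T$ a {\it tie}. It consists of two Lawlor necks, each of which stabilizes the size of the other.

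Choose $b_j>0$ so that ${\cal E}=\{x\in\R^7:\sum x_j^2/b_j\le1\}$ has volume 1 and
$$\bar q=\int_{\cal E}q>0,\qquad q(x)=x_2^2+x_3^2+x_4^2-x_5^2-x_6^2-x_7^2 .$$
The Lawlor neck \cite{La} is the special Lagrangian submanifold ${\cal N}\subset{\mathbb C}^7$ of points with coordinates $\sqrt{b_j+s^2}\,e^{i\psi_j(s)}\xi_j$, for $s\in\R$ and $\xi\in S^6$, where
$$\psi_j(s)=\int_s^\infty\frac{\sqrt{\prod b_l}\ |y|\,dy}{(b_j+y^2)\sqrt{\prod(b_l+y^2)-\prod b_l}} .$$
Its two ends are congruent. They are asymptotic to transverse planes whose angles sum to $\pi$. Let $\Gamma=c_\Gamma|x|^{-5}$ be the fundamental solution of $-\Delta$ on $\R^7$. Comparing with the classical formula for the attraction of an ellipsoid, we see that the end $s\to\infty$ is the graph over $\R^7$ of
\begin{equation}\label{field}
-\nabla(\Gamma*1_{\cal E})+O(|x|^{-20}).
\end{equation}

Regard ${\cal N}$ as lying in ${\mathbb C}^7\times\R$. On fields with $\nabla w\in L^2$ and zero limits, $Q\ge0$ and its null space is spanned by the dilation field. Indeed in the extra direction $Q$ is the Dirichlet integral. In ${\mathbb C}^7$ it is $\int|d\theta|^2+|d^*\theta|^2$ for the associated 1-form $\theta$, by \cite{Mc}. As $H^1({\cal N})=0$, a null form is the differential of a harmonic function with a limit on each end, and such forms make up a line.

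\bigskip
\noindent{\bf B. Proof of Proposition \ref{tie}:}
Write $\R^{15}=P_0\oplus\R^8$, with orthonormal bases $e_1,\dots,e_7$ and $n_0,\dots,n_7$. Define isometric maps $D_1,D_2:P_0\to\R^8$ by $D_1e_j=n_j$ and
$$D_2e_1=\sigma n_1+\sqrt{1-\sigma^2}\,n_0,\qquad D_2e_j=n_j\ \ (j=2,3,4),\qquad D_2e_j=-n_j\ \ (j=5,6,7).$$
Here $\sigma=-\frac76\bar q\lambda r^{-2}$, with $r$ large and $\lambda\in[2,3]$. Take $m_1,m_2$ near 1 and points $p_1,p_2\in P_0$ near $0$ and $re_1$. Let ${\cal N}_i$ be the image of $m_i^{1/7}{\cal N}$ under $x+iy\mapsto(p_i+x,D_iy)$, and let $\nu_i$ be the unit normal to the hyperplane containing it. Its inner end is the graph of a function $f_i$ over $P_0$.

Join the two necks by the graph of $\chi_2f_1+\chi_1f_2$, where $\chi_i$ is a fixed cutoff vanishing near $p_i$. Outside a fixed ball, translate the outer end of ${\cal N}_i$ by $d_i\nu_i$ and rotate it through an angle $\gamma_i$ in its first complex coordinate. Call its plane $P_i$. The parameters $(p_i,d_i)$ account for all translations of $P_i$.

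We use the Lyapunov--Schmidt reduction for the area, renormalized by subtracting from the area element of each end that of its plane. We make it critical among normal graphs of class $\rho^{-3}C^{2,\alpha}$ orthogonal to cutoffs of the two dilation fields, where $\rho=1+\min|x-p_i|$. On each neck the linearized problem is invertible, by part A and because the Laplacian of $\R^7$ maps $\rho^{-3}C^{2,\alpha}$ isomorphically onto $\rho^{-5}C^{0,\alpha}$. Patching these inverses gives an inverse bounded independently of $r$. Likewise $Q$ is uniformly coercive on the constrained fields. The critical value $\Phi(m,p,d,\gamma)$ is thus smooth, with uniformly bounded derivatives. The submanifold is minimal when $\partial_m\Phi=0$. Then $\partial_{(p,d)}\Phi$ gives the fluxes of the two outer ends.

At $d=\gamma=0$ the approximate solution has mean curvature $O(r^{-6})$. So the correction is $O(r^{-6})$ and changes the area by $O(r^{-12})$. We claim that at $d=\gamma=0$, together with derivatives in $(m,p)$,
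\begin{equation}\label{Phi}
\Phi={\rm const}+I+O(r^{-12}),\qquad\partial_{d_i}\Phi=O(r^{-6}),\qquad
\partial_{\gamma_i}\Phi=\pm m_i+O(r^{-6}),
\end{equation}
where, with ${\cal E}_i=p_i+m_i^{1/7}{\cal E}$,
$$I=\int_{{\cal E}_1}\int_{{\cal E}_2}\sum_j\langle D_1e_j,D_2e_j\rangle\,\partial_j^2\Gamma(x-x')\,dx\,dx' .$$
To see this, cut along $x_1=r/2$ and apply the first variation formula to each half. The cross term is $\int(f_2\cdot\partial_1f_1-f_1\cdot\partial_1f_2)$ over the cut. By (\ref{field}) we may replace $f_i$ here by $-D_i\nabla(\Gamma*1_{{\cal E}_i})$, whose Laplacian is $D_i\nabla1_{{\cal E}_i}$. Green's formula then gives $I$. The other two derivatives are, up to $O(r^{-6})$, the flux and torque of an end of ${\cal N}_i$. They are found in the same way, with a constant or linear function in place of $f_2$. Moreover $\partial_d^2\Phi$ tends as $r\to\infty$ to a positive diagonal matrix, whose entries are the capacities between the two ends of each neck.

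Set $m_1=m_2=1$, $p_1=0$, $p_2=re_1$. By (\ref{Phi}) we can solve $\partial_m\Phi=\partial_d\Phi=0$ for $(d,\gamma)=O(r^{-6})$, continuously in $\lambda$. At this point
$$\partial_p\Phi=\partial_pI+O(r^{-12}),\qquad\partial_m^2\Phi=\partial_m^2I+O(r^{-12}).$$
All second derivatives in $(m,p,d)$ other than $\partial_d^2\Phi$ are $O(r^{-6})$. For $p_2-p_1=\varrho e_1$ with $\varrho$ near $r$, Taylor's formula gives
$$I=a\,m_1m_2\Big[(m_1^{2/7}+m_2^{2/7})\varrho^{-9}-\lambda r^{-2}\varrho^{-7}\Big]+O(r^{-11}),\qquad a=35c_\Gamma\bar q>0 .$$
By translation invariance and the symmetries $(e_j,n_j)\mapsto-(e_j,n_j)$, $j\ge2$, the only component of $\partial_p\Phi$ to consider is
$$\partial_\varrho\Phi=a(7\lambda-18)r^{-10}+O(r^{-11}).$$
It vanishes for some $\lambda=\frac{18}7+O(r^{-1})$. Let $T$ be the resulting minimal submanifold and $\nu=\nu_1$. The outer ends have zero flux, hence so has the third. The graph functions therefore have no term in $|x|^{-5}$, and are $O(|x|^{-6})$.

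For this $\lambda$,
$$\partial_{m_i}^2\Phi=\tfrac{18}{49}ar^{-9}+O(r^{-11}),\qquad
\partial_{m_1}\partial_{m_2}\Phi=a(\tfrac{18}7-\lambda)r^{-9}+O(r^{-11})=O(r^{-10}).$$
So the Hessian of $\Phi$ in $(m,p,d)$ is at least
$$c\,r^{-9}|\dot m|^2+c|\dot d|^2-Cr^{-3}|\dot p|^2,$$
with $c,C$ independent of $r$. Given $w$, subtract a translation to make $z_0=0$. This changes neither $Q(w)$ nor $\langle z_0-z_1,\nu\rangle$. What is left is the $Q$-orthogonal sum of a constrained field and a variation $(\dot m,\dot p,\dot d)$, with $|\dot p|\le C|z|$ and $\dot d_1=\langle z_1-z_0,\nu\rangle$. This gives (\ref{T}) with $\vartheta=Cr^{-3}$ and $c_T$ small. \eop

\noindent{\bf C.}
We note two consequences. First, (\ref{T}) holds on $T$ truncated at any large radius, with constants $c_T/2,\ c_1,\ 2\vartheta$, if $z_i$ denotes the mean of $w$ on the $i^{th}$ boundary sphere. This follows by weak compactness, since $|A|^2=O(|x|^{-16})$.

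Second, each $z$ is the limit of a unique bounded Jacobi field $w_z$. The fluxes of $w_z$ are the components of ${\cal C}z$, where $\langle{\cal C}z,z\rangle=Q(w_z)$. By (\ref{T}), ${\rm tr}\,{\cal C}\ge2c_1-24\vartheta$, which we take to be positive.

\section{Sheets and Random Ties}

{\bf A.}
Let $S\subset\R^{15}$ be a small perturbation of a very flat 7-dimensional ellipsoid, so that most of its tangent planes are close to $\pm\R^7$. Orient it, and arrange that no Euclidean motion preserves it and reverses its orientation. For $F$ in the oriented frame bundle ${\cal F}$ of $M$, call $S_F=\exp(FS)$ a {\it sheet}. A point $\hat x=(F,y)$ of $\hat M={\cal F}\times S$ determines a point of $S_F$ and its tangent plane.

After shrinking $S$ we have two further properties. For each $y$ the resulting map ${\cal F}\to\Gr$ is a submersion. Also no two sheets coincide with opposite orientations.

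Choose a smooth positive invariant density on ${\cal F}$. Together with the volume on each sheet it gives a measure on $\hat M$, which we normalize. By concentrating the density suitably we can make its image ${\bf V}$ in $\Gr$ lie in the open set of Proposition \ref{macro}. All this is now fixed. Given a plane, a {\it random point above it} is a point of $\hat M$ chosen with the conditional law.

Until part D of section 5 we use the metric $\eps^{-2}g$, with $\eps\to0$. Global integrals and $L^2$ norms $\|\cdot\|$ are normalized by the total volume. We write $\eps^c$ for a positive power of $\eps$ which may change from line to line.

Fix $o_i\in P_i$ with $o_0=0$ and $o_1\in\R\nu$. A {\it random tie} consists of a uniform frame $F$ together with independent random points $\hat x_0,\hat x_1,\hat x_2$. Here $\hat x_i$ lies above the direction of $FP_i$, parallel translated to $\exp(Fo_i)$. For a field $u$ on $\hat M$ normal to the sheets, put
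$${\cal T}(u)=\E\big(\langle u(\hat x_0),F\nu\rangle-\langle u(\hat x_1),F\nu\rangle\big)^2,$$
and let $\nabla u$ be its derivative along the sheets.

\begin{lemma}\label{mean}
Let $1\le s\ll\eps^{-1}$. For each $u$ there is a vector field $V$ on $M$ with
\begin{eqnarray*}
&&\|u-V^\perp\|^2\le C_0{\cal T}(u)+Cs^2\big(\|\nabla u\|^2+\eps^2\|u\|^2\big),\\
&&\big\|\sup\nolimits_{B(\cdot,s)}|\nabla^jV|\,\big\|\le C_js^{-j}\|u\|,\qquad j\ge0 .
\end{eqnarray*}
The constant $C_0$ does not depend on $\vartheta$. If $u$ is $G$-invariant then $V=0$.
\end{lemma}

\pf
Let $u_*(P)$ be the conditional mean of $u$. By independence,
${\cal T}(u)\ge{\cal T}(u_*)+c\|u-u_*\|^2$.

The frames with a given value $\xi$ of $F\nu$ form a copy of $SO(14)$. On it, the two functions whose difference defines ${\cal T}(u_*)$ are right invariant under the stabilizers $K_0$ and $K_1$ of the directions of $P_0$ and $P_1$. These are distinct maximal connected subgroups. So every element of $SO(14)$ is a product of boundedly many elements of them, uniformly for small $\vartheta$. The first function is thus nearly invariant under all right translations, and hence close to its mean $\phi(\xi)$:
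$$\E\big(\langle u_*(P),\xi\rangle-\phi(\xi)\big)^2\le C{\cal T}(u),\qquad \xi\perp P .$$
Apply this to $\xi$ and $(\xi\pm\xi')/\sqrt2$, with $\xi,\xi'$ orthonormal in $P^\perp$. It follows that $\|\sqrt2\,{\cal S}\phi-\phi\|^2\le C{\cal T}(u)$, where ${\cal S}$ is the spherical mean at angle $\pi/4$ on $S^{14}$. The eigenvalue of ${\cal S}$ in degree $k$ is $\E((1+iy)/\sqrt2)^k$, with $y$ a coordinate on $S^{13}$. It is 1 for $k=0$, and at most $\frac{15}{28}<1/\sqrt2$ in modulus for $k\ge2$. So the linear part of $\phi$ is a vector field $V_0$ with $\|u-V_0^\perp\|^2\le C{\cal T}(u)$ and $\|V_0\|\le C\|u\|$.

To smooth $V_0$, take a uniform plane $P$ at $x$ and a random point above it. Take $x'$ on that sheet, with a smooth radial law at distance between $s$ and $2s$. Put $V(x)=\frac{15}8\E\,V_0(x')^\perp$, using parallel translation and projection to $P^\perp$. The kernel of this operator is smooth at scale $s$, which gives the derivative bounds. Since $V_0(x)=\frac{15}8\E\,V_0(x)^\perp$, we have $\|V-V_0\|\le C\|u-V_0^\perp\|+Cs(\|\nabla u\|+\eps\|u\|)$. Finally the construction commutes with $G$. \eop

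\noindent{\bf B.}
We now pass to finitely many sheets. Put
$$\Lambda=\eps|\log\eps|,\qquad L=\eps^{-1/8},\qquad h=\eps^{-1/4},\qquad\ell=\Lambda^{-1/2}.$$
These will be the density of the ties, their separation, the size of a cell, and the distance over which the ties screen a disturbance.

A compact connected manifold with a smooth positive density has arbitrarily fine partitions into sets of equal measure, each lying between two balls of comparable radius \cite{GL}. Partition $G\backslash{\cal F}$ in this way at scale $\eps^2$, and partition $G$ into sets $G_1,\dots,G_N$ at scale $\eps^{100}$, both for fixed metrics. Lift the first partition to sets ${\cal F}_k\subset{\cal F}$ by a fixed finite family of local sections. Choose $F_k\in{\cal F}_k$ and $\gamma_j\in G_j$, and write $S_k=S_{F_k}$. Our sheets are the $\gamma_jS_k$.

Divide $S$ into pieces comparable to balls of radius $h$. This divides each sheet into {\it cells}. We identify a field on $\gamma_jS_k$ with a field on $G_j{\cal F}_k\times S\subset\hat M$, using the action of $G$ and the identification of nearby normal spaces. Thus $\hat M$ is also divided into cells. A field is {\it invariant} if it does not depend on $j$.

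Take independent random ties, their number being $\Lambda\sum_k{\rm vol}(S_k)$ rounded up. For each, $\hat x_i\in g_i{\cal F}_{k_i}\times S$ for some $g_i\in G$ and some $k_i$, and this marks a point of $S_{k_i}$. Translate the tie so that $g_0=1$. Going through the ties in order, discard one if any of its marks is within $10L$ of an earlier mark or of another of its own.

The matrix $N|G_jg_i\cap G_{j'}|$ is doubly stochastic. By Birkhoff's theorem it is the mean of a random permutation $\pi_i$, which we choose independently for each tie. For each $j$ place a copy of $T$ in the normal coordinates of the frame $\gamma_jF$. In these coordinates the sheet $\gamma_{\pi_i(j)}S_{k_i}$ is a graph over $P_i$ of a function $\psi_i=O(\eps(1+|x|)^2)$. Join the sheet to the $i^{th}$ end of $T$ by adding the two graph functions, with $\psi_i$ cut off inside a fixed ball and the graph function of $T$ cut off between radii $L/4$ and $L/2$. We obtain a closed oriented immersed submanifold $\Sigma_0$. As $L^{-8}=\eps$, its mean curvature and all derivatives of it are $O(\eps)$.

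The same construction with one copy of each $S_k$ and of each tie, and the exact transition maps $g_i$, gives a closed manifold $\Sigma^*_0$ which is immersed in $M$ {\it modulo $G$}. Normal fields, mean curvature and $J$ make sense on it. There is an $N$-fold covering $\Sigma_0\to\Sigma_0^*$ under which the two geometries agree up to $O(\eps^{98})$. Fields on $\Sigma_0^*$ lift to the invariant fields.

\bigskip
\noindent{\bf C.}
Write $\Av_a$ for the sum over the ties $a$ of $\Sigma_0$ divided by $\Lambda\,{\rm vol}(\Sigma_0)$. For a function $f$ constant on cells, define ${\cal P}f$ on a cell $Z$ as follows. For each end attached in $Z$ add the values of $f$ at the other two ends of its tie, and divide the total by $\Lambda|Z|$. Let ${\cal P}_0$ be the expectation of this operator before any ties are discarded.

\begin{lemma}\label{random}
For small $\eps$ the choices can be made so that:

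(i) the number of ends in each cell $Z$ is comparable to $\Lambda|Z|$, and the corresponding diagonal blocks of ${\cal C}$ sum to $\Lambda|Z|(b\,{\rm Id}+o(1))$, for a fixed smooth function $b>0$ on $\hat M$;

(ii) $\Av_a\langle u_{a,0}-u_{a,1},\nu\rangle^2={\cal T}(u)+O(\eps^c)\|u\|^2$ for all normal fields $u$ constant on cells, where $u_{a,i}$ are the values at the ends of $a$;

(iii) $\|{\cal P}-{\cal P}_0\|_{L^2\to L^2}\le\eps^c$.
\end{lemma}

\pf
Before discarding, each assertion concerns a sum of independent symmetric matrices, one for each random tie with its permutations. The expectations are the stated ones up to $O(\eps^c)$. In (i) this is because the diagonal blocks are averaged over all rotations of the normal space, and ${\rm tr}\,{\cal C}>0$. Each summand is bounded, as a quadratic form, by a multiple of the diagonal operator which counts its ends in each cell and divides by $\Lambda|Z|$. So the norm of each summand, and the norm $v$ of the sum of the variances, are at most $C/(\Lambda h^7)\le C\eps^{3/4}$. The dimension $n$ is at most a power of $\eps^{-1}$. By the matrix Bernstein inequality \cite{Tr}, a deviation $\delta$ has probability at most $2n\exp(-c\delta^2/(v+\eps^{3/4}\delta))$. Take $\delta=\eps^{1/4}$.

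It remains to see that only a fraction $O(\eps^c)$ of the ends in each cell are discarded, since they then contribute $O(\eps^c)$ to these operators. Given the frame of a tie, its three positions on $S$ are independent with bounded densities. Condition a new tie to have a mark in $Z$. Its probability of conflict with the earlier ties is at most a sum of independent terms, one for each of them. Each term is $O((\eps L)^7)$ and the sum has mean $O(\Lambda L^7)=O(\eps^{1/8}|\log\eps|)$. By Chernoff's bound the sum is at most $\eps^{1/9}$ for all $Z$, with probability tending to 1. A conflict within one tie has probability $O((\eps L)^7)$. Apply Chernoff's bound again, to the successive ties. \eop

Fix a small $b_0>0$. Let ${\cal G}$ be the operator along the sheets with kernel $\Lambda\,{\rm dist}^{-5}\exp(-b_0{\rm dist}/\ell)$, followed by averaging over cells. Both ${\cal G}$ and ${\cal P}$ are uniformly bounded on $L^2$ and $L^\infty$, and preserve invariance.

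\begin{lemma}\label{mix}
There is an integer $n_0$ with the following property. Let $f=f_\eps$ be uniformly bounded and constant on cells. Suppose that $\|f\|=O(\eps^4)$, or that $f$ is invariant and $\|f\|\to0$. Then $({\cal GP})^{n_0}f\to0$ uniformly.
\end{lemma}

\pf
A ball of radius $\ell$ in $M$ has normalized volume comparable to $(\eps\ell)^{15}\gg\eps^8$. So in either case the mean of $|f|$ over the part of $\hat M$ above any such ball tends to zero.

We first show that ${\cal B}_0f\to0$ uniformly, where ${\cal B}_0=({\cal GP}_0)^{113}$. This operator is dominated by a multiple of the transition operator of a random walk. At each step the walk moves along a sheet and then crosses a random tie, and its position is rerandomized within a cell a bounded number of times. In fixed charts every cell is comparable to a box. So each rerandomization is dominated by a multiple of an average of translations, of size $O(h)=o(\ell)$.

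Condition on these translations and on the pairs of ends used, and rescale $M$ by $\ell^{-1}$. As a function of the remaining variables, the final point and plane converge in $C^1_{\rm loc}$ to those of the following walk in $\R^{15}$. It makes a step with a density in its current plane, and then replaces that plane by a uniformly chosen one in the relative position of some pair $(P_i,P_j)$.

By Ragozin's theorem \cite{R}, on an isotropy irreducible space of dimension $n$ a convolution of $n$ atomless zonal measures is absolutely continuous. The oriented Grassmannian has dimension 56. So the planes at times $0,56,112$ almost surely span $\R^{15}$, and the final point and plane have an absolutely continuous joint law. By Sard's theorem the limiting map is a submersion almost everywhere. Hence, outside an event of arbitrarily small probability, the laws for small $\eps$ have uniformly bounded densities. The last point above the plane has a smooth conditional law. This proves that ${\cal B}_0f\to0$.

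Put ${\cal B}=({\cal GP})^{113}={\cal B}_0+{\cal R}$. Then ${\cal R}$ is bounded on $L^\infty$, and has norm $O(\eps^c)$ on $L^2$ by Lemma \ref{random}. We have
$${\cal B}^nf=\sum_{j<n}{\cal R}^j{\cal B}_0{\cal B}^{n-1-j}f+{\cal R}^nf .$$
Each term of the sum tends to zero uniformly by the first part. So does the last term for a large fixed $n$, since the number of cells is at most a power of $\eps^{-1}$. \eop

\section{Estimates for the Jacobi Operator}

{\bf A.}
On $\Sigma_0$ let $\rho$ be 1 plus the distance to the centre of the nearest tie, and let $\omega=\Lambda+\rho^{-15/2}$. With $|\cdot|_{k,\alpha}$ denoting H\"older norms on unit balls, set
$$\|u\|_{\cal X}=\sup|u|+\sup\omega^{-1/2}|\nabla u|_{1,\alpha},\qquad
\|f\|_{\cal Y}=\sup\omega^{-1}|f|_{0,\alpha}.$$
Then $\|H\|_{\cal Y}\le C/|\log\eps|$. The mean curvature of the graph of $u$, projected to the normal bundle, is $H-Ju+{\cal Q}(u)$, where for small $u,u'$
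\begin{equation}\label{nonlin}
\|{\cal Q}(u)-{\cal Q}(u')\|_{\cal Y}\le C\big(\|u\|_{\cal X}+\|u'\|_{\cal X}+\|H\|_{\cal Y}\big)\|u-u'\|_{\cal X},\qquad{\cal Q}(0)=0 .
\end{equation}
Indeed each nonlinear term contains either the ambient curvature, which is $O(\eps^2)$, or two factors from $A,\nabla A,\nabla u,\nabla^2u$, each of which is $O(\omega^{1/2})$.

On each sheet define
$$\omega_j(x)=\int_{{\rm dist}(x,y)\le\ell}(1+{\rm dist}(x,y))^{-5-j}\,\omega(y)\,dy,\qquad j=0,1,2,$$
with the unnormalized volume. Use the separation $L$ of the ties at distances up to $h$, and Lemma \ref{random}(i) beyond. Since $h^2L^{-7}\to0$ and $hL^{-7}\le\ell^{-1}$, we get
\begin{equation}\label{pot}
\omega_0\le C,\qquad\omega_1\le C(\ell^{-1}+\rho^{-6}),\qquad
\omega_2\le C|\log\eps|\min(\rho,L)^{-7}.
\end{equation}
Also $\int\omega\le C\Lambda$ and $\int\omega_2\le C\Lambda|\log\eps|$.

Suppose $|u|\le1$ and $\|Ju\|_{\cal Y}\le1$. Cut $u$ off in a fixed core of each tie and regard it as a field on the sheets. By interior Schauder estimates its Laplacian is then bounded in ${\cal Y}$. Green's formula on balls of radius $\ell$ gives
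\begin{equation}\label{green}
|\nabla u|\le C\omega_1,\qquad|\nabla^2u|_{0,\alpha}\le C\omega_2,\qquad\mbox{and so}\quad\|u\|_{\cal X}\le C .
\end{equation}

Call $\Sigma$ {\it admissible} if it is the graph over $\Sigma_0$ of a field of ${\cal X}$-norm $o(1)$, and its mean curvature is $O(\eps)$ in $C^2$. Applying (\ref{green}) to that field shows that $|A|\le C\omega_2$ on $\Sigma$. By elliptic regularity (\ref{nonlin}) holds on $\Sigma$, and its Jacobi operator differs from that of $\Sigma_0$ by $o(1)$ as a map ${\cal X}\to{\cal Y}$.

\bigskip
\noindent{\bf B.} The first estimate passes from $L^2$ bounds to uniform ones.

\begin{lemma}\label{sup}
On an admissible submanifold, $\|u\|_{\cal X}\le C(\|Ju\|_{\cal Y}+\eps^{-4}\|u\|)$. For invariant fields on $\Sigma_0$ the factor $\eps^{-4}$ may be omitted.
\end{lemma}

\pf
It suffices to treat $\Sigma_0$. If the lemma fails then by (\ref{green}) there is a sequence $\eps\to0$ with $\sup|u|=1$, $\|Ju\|_{\cal Y}\to0$, and $\|u\|$ as in Lemma \ref{mix}. Let $\bar u$ be the average of $u$ on each cell. By (\ref{pot}) and (\ref{green}), $|u-\bar u|\le C\rho^{-5}+o(1)$. So on bounded parts of each tie, $u$ is within $o(1)$ in $C^1$ of the Jacobi field $w_z$, where $z$ consists of the values of $\bar u$ at the three ends.

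After cutting off as above, $|\Delta u|\le C\rho^{-14}+o(\omega)$ on each sheet. The mass of $\Delta u$ near the $i^{th}$ end of a tie is the flux $({\cal C}z)_i+o(1)$. Rescale a sheet by $\ell^{-1}$ about any point. By Lemma \ref{random}(i), every subsequential limit of $\bar u$ is a bounded solution on $\R^7$ of
$$\Delta u=bu+f .$$
Here $b$ is a positive constant and $|f|$ is at most a multiple of the weak limit of ${\cal P}|\bar u|$. Inverting $b-\Delta$, and taking $b_0^2<\min b$, we conclude that
$$|\bar u|\le C\,{\cal GP}|\bar u|+o(1)$$
uniformly. Iterate this $n_0$ times and apply Lemma \ref{mix}. Then $\bar u\to0$ uniformly, and so $u\to0$ uniformly, a contradiction. \eop

\noindent{\bf C.}
For an ambient field $W$, the field $JW^\perp$ measures the change of mean curvature along the flow of $W$. Hence, apart from terms linear in $H$ and $\nabla H$,
\begin{equation}\label{amb}
|JW^\perp|\le C\big(|\nabla^2W|+|A||\nabla W|+|R||W|\big).
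\end{equation}

\begin{lemma}\label{form}
If $\vartheta$ is small enough, then for small $\eps$:

(i) $Q(u)\ge c\int\omega|u|^2$ for invariant fields $u$ on $\Sigma_0$;

(ii) if $\Sigma$ is admissible, $\|u\|=1$ and $Q(u)\le\eps^{3/2}$, there is a vector field $V$ on $M$, with $\|\nabla^jV\|\le C_j$ for all $j$, such that $w=u-V^\perp$ satisfies
$$\int|\nabla w|^2+\omega|w|^2\le\eps^{1+c}.$$
\end{lemma}

\pf
Let $B_a$ be the part of the tie $a$ within radius $L$, and let $z_{a,i}$ be the means of $u$ on its boundary spheres. Let $v_a\in\R^{15}$ minimize $\sum_i|z_{a,i}-v^{\perp_i}|^2$, where $\perp_i$ is projection to $P_i^\perp$, and call the minimum $\delta_a^2$. Then $|v_a|\le C|z_a|$. Regard $v_a$ as a constant field in the coordinates of the tie, and put $w_a=u-v_a^\perp$. Let ${\cal D}$ be the normalized integral of the function equal to $|\nabla w_a|^2$ on each $B_a$ and to $|\nabla u|^2$ elsewhere.

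Extend $u$ from the annuli $L\le\rho\le2L$ across the holes, to get a field $\tilde u$ on the sheets. Let $\bar u$ be its cell average. Outside the $B_a$ we have $|A|^2=o(\eps^{3/2})$ by (\ref{pot}). So
$$\|\tilde u\|\le C\|u\|,\qquad\|\nabla\tilde u\|^2\le C{\cal D}+\eps^{3/2}\|\tilde u\|^2 .$$
The trace and Poincar\'e inequalities on the cells give
\begin{equation}\label{cell}
\Lambda\|\tilde u-\bar u\|^2+\Lambda\Av_a\sum_i|z_{a,i}-\bar u_{a,i}|^2\le\eps^c\big({\cal D}+\Lambda\|\tilde u\|^2\big),
\end{equation}
because $h^2L^{-7}=\eps^{3/8}$. With Hardy's inequality on each $B_a$ it follows that
\begin{equation}\label{norm}
\int|\nabla u|^2+\omega|u|^2\le C\big({\cal D}+\Lambda\|\tilde u\|^2\big).
\end{equation}

Now work on one $B_a$, with unnormalized integrals. By (\ref{amb}), $|Jv_a^\perp|\le C\eps|v_a|$, and ${\rm vol}(B_a)\le C\eps^{-7/8}$. On the boundary, which has area $O(L^6)$, we have $|\nabla v_a^\perp|\le C|\log\eps|L^{-7}|v_a|$. Integration by parts gives
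$$|Q_{B_a}(u)-Q_{B_a}(w_a)|\le\eps^c\Big(|z_a|^2+\int_{B_a}|\nabla w_a|^2\Big).$$
The boundary means of $w_a$ are $z_{a,i}-v_a^{\perp_i}+O(\eps^c|z_a|)$. The form $Q_{B_a}$ differs from that of the truncated $T$ by $o(1)\int(|\nabla w_a|^2+\omega|w_a|^2)$. So part C of section 3 yields
$$Q_{B_a}(u)\ge c\int_{B_a}|\nabla w_a|^2+c_1\langle z_{a,0}-z_{a,1},\nu\rangle^2-3\vartheta\delta_a^2-\eps^c|z_a|^2 .$$

To bound $\delta_a$, apply Lemma \ref{mean} to $\tilde u$ with $s=\eps^{-3/8}$, so that $h\ll s\ll\ell$. Use the value of $V$ at the tie as a competitor for $v_a$. By (\ref{cell}) and Lemma \ref{random}(i),
$$\Lambda\Av_a\delta_a^2\le C_1\Lambda{\cal T}(\tilde u)+\eps^c\big({\cal D}+\Lambda\|\tilde u\|^2\big),$$
where $C_1$ does not depend on $\vartheta$. We fix $\vartheta$ so that $12\vartheta C_1<c_1$. Sum over $a$, add the exterior region, and use (\ref{cell}) and Lemma \ref{random}(ii). We get
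\begin{equation}\label{garding}
Q(u)\ge c\big({\cal D}+\Lambda{\cal T}(\tilde u)\big)-\eps^{c_2}\Lambda\|\tilde u\|^2
\end{equation}
for some small $c_2>0$.

If $u$ is invariant then $V=0$, so $\Lambda\|\tilde u\|^2\le C({\cal D}+\Lambda{\cal T}(\tilde u))$. Now (i) follows from (\ref{norm}) and (\ref{garding}).

In case (ii), (\ref{garding}) gives ${\cal D}+\Lambda{\cal T}(\tilde u)\le C\eps^{c_2}\Lambda$. Apply Lemma \ref{mean} again, with $s=\ell\eps^{-c_2/4}$. Then $\|\tilde u-V^\perp\|^2\le C\eps^{c_2/2}$. The quantity ${\cal D}$ formed from $V^\perp$ is at most $Cs^{-2}=C\eps^{c_2/2}\Lambda$. Apply (\ref{norm}) to $u-V^\perp$. \eop

\noindent{\bf D.}
For invariant $u$, Lemma \ref{form}(i) gives $\int\omega|u|^2\le C\|Ju\|_{\cal Y}\int\omega|u|$, and so $\|u\|\le C\|Ju\|_{\cal Y}$. By Lemma \ref{sup}, $J:{\cal X}\to{\cal Y}$ has a uniformly bounded inverse on $\Sigma_0^*$. By (\ref{nonlin}) and the contraction principle there is a minimal graph $\Sigma_1^*$ over $\Sigma_0^*$, of norm $O(1/|\log\eps|)$. Its lift is an admissible graph $\Sigma_1$ over $\Sigma_0$, with mean curvature $O(\eps^{98})$ in each $C^j$.

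In the next lemma we use the original metric $g$. Let $\Pi$ be the $L^2$ projection onto the normal parts of the fields in $\mathfrak g$.

\begin{lemma}\label{spec}
Let $\Sigma$ be $\Sigma_1$, or a minimal graph over it of ${\cal X}$-norm $O(\eps^{90})$. For small $\eps$, the operator $J+\Psi$ is positive definite on $\Sigma$, and $\|(J+\Pi)u\|\ge c\|u\|$.
\end{lemma}

\pf
Otherwise there is a sequence $\eps\to0$ with $\|u\|=1$ and $\|(J+B)u\|\to0$. Here $B=\Pi$, or $B=\Psi+\lambda$ for some $\lambda=\lambda_\eps\ge0$. Then $Q(u)\le C$, which is $C\eps^2$ in the rescaled metric. So $u=V^\perp+w$ as in Lemma \ref{form}(ii). In particular $\|w\|\to0$ and $\|V\|_{H^j}\le C_j\eps^{-j}$.

Let ${\bf V}_\eps$ be the invariant measure obtained by averaging $\Sigma_1^*$ over $G$. Then ${\bf V}_\eps\to{\bf V}$, because the ties have negligible volume. Let ${\cal J}$ be the operator on vector fields on $M$ associated with the form $Q_{{\bf V}_\eps}(W)+\langle BW^\perp,W^\perp\rangle_{L^2({\bf V}_\eps)}$, with $\Pi$ now taken in $L^2({\bf V}_\eps)$. By Proposition \ref{macro} and elliptic regularity we can solve
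$${\cal J}W=V,\qquad\|W\|_{H^2}+\lambda\|W\|\le C,$$
where $\lambda=0$ if $B=\Pi$. As ${\cal J}$ commutes with $G$, the fields $V$, $W$ and $\lambda W$ are $O(\eps^{-12})$ in $C^4$. The $N$ points of $\Sigma$ above a point of $\Sigma_1^*$, with their planes, are equidistributed in a $G$-orbit to within $O(\eps^{90})$. So in the integrals over $\Sigma$ below, expressions in $V$ and $W$ alone may be averaged over $G$ with error $o(1)$. This gives $\|V\|\ge c$ and
$$\langle V^\perp,(J+B)W^\perp\rangle=\langle V,{\cal J}W\rangle+o(1)=\|V\|^2+o(1).$$
By (\ref{amb}) it also gives
$$|\langle w,(J+B)W^\perp\rangle|\le C\|w\|+C\Big(\int|A||w|^2\Big)^{1/2}\Big(\int|A|\Big)^{1/2}+o(1).$$

In the metric $g$ we have $|A|\le C\eps^{-1}\omega_2$, so $\int|A|\le C|\log\eps|^2$. Since $\omega_0\le C$, the Newtonian potential of $\omega_2$ on balls of radius $\ell$ is at most $C|\log\eps|$. Schur's test then gives, in the rescaled metric,
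$$\int\omega_2|w|^2\le C|\log\eps|\int\big(|\nabla w|^2+\omega|w|^2\big)\le C|\log\eps|\,\eps^{1+c}.$$
Hence $\langle w,(J+B)W^\perp\rangle\to0$. But then
$$\|V\|^2+o(1)=\langle u,(J+B)W^\perp\rangle=\langle(J+B)u,W^\perp\rangle\to0,$$
a contradiction. \eop

\section{Existence of Stable Minimal Submanifolds}

A minimal immersion is {\it simple} if each component contains a point which is not a multiple point. We use three facts from White \cite{W}. Every closed minimal immersion factors through a covering of a simple one. The multiple points of a simple one form a closed set of measure zero. For a generic metric in any conformal class, every simple closed minimal immersion of less than half the ambient dimension is an embedding.

\begin{theorem}\label{main}
There is a smooth metric on $S^{15}$, with all sectional curvatures in the interval $(0.294,\,1.17)$, which has a closed, connected, oriented, embedded, strictly stable minimal submanifold of dimension $7$.
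\end{theorem}

\pf
On $\Sigma_1$, in the rescaled metric, Lemmas \ref{sup} and \ref{spec} give
$$\|u\|_{\cal X}\le C\eps^{-6}\|(J+\eps^2\Pi)u\|_{\cal Y}.$$
Also $\|H\|_{\cal Y}=O(\eps^{97})$. By (\ref{nonlin}) and the contraction principle, the equation
$$H-Ju+{\cal Q}(u)=\eps^2\Pi u$$
has a solution with $\|u\|_{\cal X}=O(\eps^{91})$. Write $\Pi u=\xi^\perp$ with $\xi\in\mathfrak g$. The first variation of the graph of $u$ along the Killing field $\xi$ is zero. Thus $\|\xi^\perp\|^2(1+o(1))=0$, and the graph $\Sigma$ is a smooth closed minimal submanifold of $(M,g)$. On it $J+\Psi>0$, by Lemma \ref{spec}.

Let $\Sigma'$ be the simple immersion covered by one component of $\Sigma$. Lifting normal fields shows that $J+\Psi>0$ on $\Sigma'$.

For small $\eps$, $\Sigma'$ is orientable. Suppose not, and consider the part of a sheet outside the $B_a$, which is simply connected. Its map to $\Sigma'$ then has a second lift to $\Sigma$ with the opposite orientation. In the rescaled metric $|A|=o(1)$ along this lift, so it crosses no neck and stays on one sheet. Letting $\eps\to0$ we find two sheets which coincide with opposite orientations, contrary to the choice of $S$.

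Now fix $\eps$. The multiple points of $\Sigma'$ form a closed null set, so we can choose $\zeta$ as in Lemma \ref{lower} with $J+\zeta\Psi>0$. That lemma gives a metric with curvatures in ${\cal I}$ for which $\Sigma'$ is minimal and strictly stable. By the implicit function theorem $\Sigma'$ persists for all nearby metrics, as a simple strictly stable minimal immersion. Since $14<15$, it is an embedding for a generic one of these. \eop

\begin{corollary}\label{sde}
On this strictly $1/4$-pinched sphere no SDE satisfies $H_7<0$.
\end{corollary}

\pf
Let $\Sigma$ be the submanifold of the theorem. By It\^o's formula and minimality,
$$\frac d{dt}\Big|_{t=0}\E\,{\rm vol}(F_t\Sigma)=\frac12\sum_{i=1}^mQ\big((X^i)^\perp\big)\ge0 .$$
On the other hand the Jacobian of $F_t$ along $\Sigma$ is at most $\frac17\sum_j|TF_t(e_j)|^7$, with equality at $t=0$. So $H_7<0$ would make this derivative negative. \eop

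\noindent{\bf Remark:}

The conclusion of Theorem \ref{main} holds for an open set of metrics. Since the submanifold is oriented, it is also a stable integral cycle of multiplicity one. The dimensions are dictated by the method: a tie needs a direction outside the 14-dimensional span of a Lawlor neck, and Proposition \ref{macro} uses the octonionic Hopf fibration. We have not decided the conjecture in other dimensions, in particular for minimal surfaces. Nor have we found the pinching constant above which its conclusion holds in all dimensions. By Theorem \ref{main} and \cite{SX} that constant lies between $0.251$ and $0.77$.

\begin{thebibliography}{99}
\bibitem{Am} Yu. A. Aminov, On the instability of a minimal surface in an $n$-dimensional Riemannian space of positive curvature. Mat. Sb. 100 (1976).
\bibitem{AP} C. Arezzo and F. Pacard, Complete embedded minimal $n$-submanifolds in ${\mathbb C}^n$. arXiv:math/0103130.
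\bibitem{BH} C. B\"ar and B. Hanke, Local flexibility for open partial differential relations. Comm. Pure Appl. Math. 75 (2022).
\bibitem{Be} A. L. Besse, Einstein Manifolds. Springer, 1987.
\bibitem{CM} D. Cioranescu and F. Murat, Un terme \'etrange venu d'ailleurs. In: Coll\`ege de France Seminar, vol. II. Pitman, 1982.
\bibitem{E} K. D. Elworthy, Stochastic flows on Riemannian manifolds. In: Diffusion Processes and Related Problems in Analysis, vol. II. Birkh\"auser, 1992.
\bibitem{ER} K. D. Elworthy and S. Rosenberg, Homotopy and homology vanishing theorems and the stability of stochastic flows. Geom. Funct. Anal. 6 (1996).
\bibitem{FT} G. Franz and F. Trinca, On the stability of minimal submanifolds in conformal spheres. J. Geom. Anal. 33 (2023).
\bibitem{GL} G. Gigante and P. Leopardi, Diameter bounded equal measure partitions of Ahlfors regular metric measure spaces. arXiv:1510.05236.
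\bibitem{H} R. Howard, The nonexistence of stable submanifolds, varifolds, and harmonic maps in sufficiently pinched simply connected Riemannian manifolds. Michigan Math. J. 32 (1985), 321--334.
\bibitem{HW} Z.-J. Hu and G.-X. Wei, On the nonexistence of stable minimal submanifolds and the Lawson--Simons conjecture. Colloq. Math. 96 (2003), 213--223.
\bibitem{KM} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold. Ann. of Math. 175 (2012).
\bibitem{La} G. Lawlor, The angle criterion. Invent. Math. 95 (1989).
\bibitem{LS} H. B. Lawson and J. Simons, On stable currents and their application to global problems in real and complex geometry. Ann. of Math. 98 (1973), 427--450.
\bibitem{Li} X.-M. Li, Stochastic differential equations on noncompact manifolds: moment stability and its topological consequences. Probab. Theory Related Fields 100 (1994); arXiv:1911.07900.
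\bibitem{Mc} R. C. McLean, Deformations of calibrated submanifolds. Comm. Anal. Geom. 6 (1998).
\bibitem{MM} M. J. Micallef and J. D. Moore, Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes. Ann. of Math. 127 (1988).
\bibitem{R} D. L. Ragozin, Zonal measure algebras on isotropy irreducible homogeneous spaces. J. Funct. Anal. 17 (1974).
\bibitem{SX} Y.-B. Shen and H.-Q. Xu, On the nonexistence of stable minimal submanifolds in positively pinched Riemannian manifolds. In: Geometry and Topology of Submanifolds X. World Scientific, 2000.
\bibitem{TU} F. Torralbo and F. Urbano, Index of compact minimal submanifolds of the Berger spheres. arXiv:2110.08027.
\bibitem{Tr} J. A. Tropp, User-friendly tail bounds for sums of random matrices. Found. Comput. Math. 12 (2012).
\bibitem{W} B. White, Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents. arXiv:1901.05148.
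\end{thebibliography}
\end{document}
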